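\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\sgn}{\operatorname{sign}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\subjclass[2020]{35R11, 35B10, 35B06, 47H10}
\keywords{Fractional Laplacian, bounded entire solutions, periodic solutions, spatial chaos}

\begin{document}

\title[Chaotic solutions to fractional equations on the line]
{Existence of chaotic solutions to autonomous\\ fractional equations on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A bounded solution of $-u''=f(u)$ in $\R$ is monotone, or an even pulse, or periodic and even. It has been asked whether this remains true for $(-\Delta)^su=f(u)$. We show that the answer is negative for every $s\in(0,1)$. More precisely, we find polynomials $f$ for which the equation has oscillating bounded solutions whose crests and troughs are tall or short according to any prescribed sequence. These include a continuum of nonperiodic solutions, and periodic solutions with no axis of symmetry. For $s>1/2$ one may take $f(u)=u+u^p$ with $p$ any large integer. The classification also fails for every unbounded, nonaffine, complete Bernstein function of the Laplacian.
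\end{abstract}

\maketitle

\section{Introduction}

For $0<s<1$, the fractional Laplacian on the line is the operator
\[
(-\Delta)^su(x):=c_s\,PV\int_\R\frac{u(x)-u(y)}{|x-y|^{1+2s}}\,dy,
\]
where the constant $c_s$ is chosen to make its symbol equal to $|\xi|^{2s}$. This paper is about the bounded solutions of the autonomous equation
\begin{equation}\label{eq}
(-\Delta)^su=f(u)\quad\text{in }\R,
\end{equation}
with $f$ locally Lipschitz. When $s=1$, conservation of energy gives a complete list. A nonconstant bounded solution is monotone (a layer), or is even about a point and monotone on each side of it (a ground state), or is periodic. In the last case it is even about each of its extrema and monotone between a maximum and the next minimum. We call this the \emph{ODE classification}.

Whether the ODE classification holds for $0<s<1$ is a question recorded by Cabr\'e in \cite[Section~5]{Cabre}, in connection with the work \cite{CCM2} of Cabr\'e, Csat\'o, and Mas. The answer is positive in two cases, both with $s=1/2$. Amick and Toland \cite{AT} found all bounded solutions of the Benjamin--Ono equation, and Toland \cite{Toland} did the same for the Peierls--Nabarro equation. For other nonlinearities, particular classes of solutions are known to behave as in the local case. This is so for layers \cite{CSM,CSire}, for ground states of pure powers \cite{FL}, and for periodic constrained minimizers \cite{CCM2}. Bruell and Pei \cite{BP} proved the evenness of periodic waves of related equations under a reflection hypothesis on their profile. Very recently, an ODE-like classification has also been obtained for singular solutions of fractional Yamabe equations, which reduce to an autonomous nonlocal equation on the line; see \cite{ADDRW,JLX}.

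In the opposite direction, Dipierro, Patrizi, and Valdinoci \cite{DPV} constructed chaotic solutions of nonlocal equations with a potential modulated in $x$. Such a modulation already produces chaos when $s=1$. To our knowledge, no bounded solution of the autonomous equation \eqref{eq} outside the ODE classification was known.

We answer the question in the negative for all $s\in(0,1)$. We take $f(u)=u+h(u)$, where $h$ is very small for $|u|<1$ and rises steeply at $|u|=1$. Precisely, $h$ is a Lipschitz function in $[-2,2]$ such that
\begin{equation}\label{hyp}
\begin{cases}
|h(t)|\le\eta&\text{if }|t|\le1-\delta,\\
-\eta\le\sgn(t)\,h(t)\le H&\text{if }|t|\le2,\\
\sgn(t)\,h(t)\ge1/2&\text{if }1+\delta\le|t|\le2.
\end{cases}
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
Given $s\in(0,1)$, $H\ge1$, and $\epsilon\in(0,1/4)$, there exist $\delta,\eta\in(0,\epsilon)$ with the following property. Let $h$ satisfy \eqref{hyp} and let $\omega=(\omega_k)_{k\in\Z}$ be any sequence of zeros and ones.

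Then, there exist a solution $u:\R\to(-2,2)$ of
\[
(-\Delta)^su=u+h(u)\quad\text{in }\R
\]
and points $(x_k)_{k\in\Z}$, with $x_0=0$ and $|x_{k+1}-x_k-\pi|\le\epsilon$, such that:
\begin{itemize}
\item[$(i)$] $|u(x)-(-1)^k\sin(x-x_k)|\le\epsilon$ for all $x\in[x_k,x_{k+1}]$.
\item[$(ii)$] The maximum of $|u|$ in $[x_k,x_{k+1}]$ is smaller than $1-2\delta$ if $\omega_k=0$, and larger than $1-\delta$ if $\omega_k=1$.
\item[$(iii)$] If $\omega$ has an even period $P$, then $u$ can be taken periodic, with period $x_P$.
\end{itemize}
In addition, if $s>1/2$ then $\delta$ and $\eta$ do not depend on $H$.
\end{theorem}

Thus each half-wave of the solution can be made tall or short, independently of all the others. Since \eqref{hyp} is a mild requirement, we obtain counterexamples in several familiar classes.

\begin{corollary}\label{cor}
Let $s\in(0,1)$. In each of the following cases, \eqref{eq} has a continuum of bounded solutions, no two of them translates, which are not periodic and have no limit at $\pm\infty$. It also has a periodic solution which is not even about any point.
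\begin{itemize}
\item[$(i)$] $f$ is a suitable odd polynomial.
\item[$(ii)$] $f=-W'$ for a suitable smooth, even, double-well potential $W$.
\item[$(iii)$] $s>1/2$ and $f(u)=u+u^p$, where $p$ is any integer larger than some $p_0(s)$.
\item[$(iv)$] $f$ is any member of a suitable sequence of polynomials converging locally uniformly to $f_0$, where $f_0$ is a given continuous function that vanishes somewhere.
\end{itemize}
\end{corollary}

For even $p$, the nonlinearity in $(iii)$ is convex. By $(iv)$, the classifications in \cite{AT,Toland} are destroyed by arbitrarily small locally uniform perturbations of the nonlinearity. Our results do not decide the question for the particular nonlinearities $u-u^3$ and $u^p-u$.

\subsection{Laplace transforms and periodized kernels}

Our argument shares a device with the work \cite{CCM1} of Cabr\'e, Csat\'o, and Mas on periodic nonlocal-CMC surfaces. They write their kernel as the Laplace transform of a nonnegative function, and deduce that its periodization decreases on half a period; see \cite[Section~3]{CCM1}. Together with a rearrangement inequality on the circle, this makes minimizers symmetric. Our kernel is also a Laplace transform, and we use the monotonicity of its periodization in Theorem~\ref{general} $(i)$.

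The kernel is the resolvent of $(-\Delta)^s$ at a point inside its spectrum. We have
\begin{equation}\label{split0}
\frac1{|\xi|^{2s}-1}=\frac{1/s}{\xi^2-1}+\widehat R(\xi),
\end{equation}
where $R$ is the Laplace transform, evaluated at $|x|$, of a positive function. Splittings of this kind appear in the spectral theory of Kwa\'snicki \cite{Kw}. Thus the equation in Theorem~\ref{main} is solved by $u=z+R*h(u)$, where $z$ is a harmonic oscillator forced by $h(u)$. For $s=1$ the kernel $R$ vanishes.

The following heuristic explains the construction. Suppose that $z$ oscillates with amplitude slightly below $1$, so that by itself it never activates $h$. Place a small bump of $h(u)$ at one out of every $N$ crests. To first order, $u$ is lifted by a multiple of the $2\pi N$-periodization of $R$. Since this function decreases on half a period, the crests that carry a bump are lifted more than all the others. Hence they alone can reach the level $1$, and in this way sustain the bumps. For arbitrary patterns we need a quantitative form of this comparison, which comes from the same Laplace transform; see Lemma~\ref{lem:per}.

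Two more tools enter the proof. The first is a conserved quantity, which prevents the amplitude of $z$ from drifting. It is a kernel form of the Hamiltonian identities in \cite{CSM,CSire,BS}. The second is Krasnosel'skii's expansion argument \cite{Kr}, which we use for the masses of the bumps.

\subsection{Other nonlocal operators}

A function $\psi:(0,\infty)\to[0,\infty)$ is a \emph{complete Bernstein function} if it extends holomorphically to $\C\setminus(-\infty,0]$ with $\operatorname{Im}\psi\ge0$ in the upper half-plane; see \cite[Chapter~6]{SSV}. Let $L=\psi(-d^2/dx^2)$ be the operator with symbol $\psi(\xi^2)$. Examples are $(1-\Delta)^s$, $-\Delta+(-\Delta)^s$, $\log(1-\Delta)$, and the operator with symbol $\xi\tanh\xi$. Our second result shows that, when $\psi$ is unbounded, the ODE classification is valid for all $f$ only if $L$ is local.

\begin{theorem}\label{general}
Let $\psi$ be an unbounded complete Bernstein function which is not affine.

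Then, the statement of Theorem~\ref{main}, except for its last sentence, holds for distributional solutions of $Lu=\psi(1)u+h(u)$ and for the following sequences, with $\delta$ and $\eta$ depending on $\psi$, $N$, $H$, and $\epsilon$:
\begin{itemize}
\item[$(i)$] the characteristic function of $2N\Z$, for any given integer $N\ge2$;
\item[$(ii)$] all sequences which vanish outside $2N\Z$, if $N$ is large enough depending on $\psi$.
\end{itemize}
\end{theorem}

\subsection{Plan of the paper}
\begin{itemize}
\item[---] Section~\ref{s:kernel} treats the kernel $R$, its periodization, and the conserved quantity.
\item[---] In Section~\ref{s:existence} we construct the solutions and prove Theorems~\ref{main} and~\ref{general}.
\item[---] In Section~\ref{s:failure} we deduce Corollary~\ref{cor}.
\item[---] Appendix~\ref{app} extends the splitting \eqref{split0} to complete Bernstein functions.
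\end{itemize}

\section{The resolvent kernel and a conserved quantity}\label{s:kernel}

From now on $\psi$ is as in Theorem~\ref{general}, the main case being $\psi(\lambda)=\lambda^s$. We set
\[
\lambda_0:=\psi(1)\qquad\text{and}\qquad c:=1/\psi'(1).
\]
If $\varphi\in C_c^\infty(\R)$, then $L\varphi$ and all its derivatives are integrable, by the L\'evy--Khintchine formula. Hence $Lu$ is defined by duality for every bounded function $u$.

\begin{lemma}\label{lem:split}
There is a nonzero positive measure $\nu$ on $(0,\infty)$, with $\int t^{-1}d\nu(t)<\infty$, such that the function
\begin{equation}\label{R}
R(x):=\int_0^\infty e^{-t|x|}\,d\nu(t)
\end{equation}
satisfies
\begin{equation}\label{split}
\frac1{\psi(\xi^2)-\lambda_0}=\frac c{\xi^2-1}+\widehat R(\xi)\qquad\text{for }\xi\ne\pm1.
\end{equation}
If $\psi(\lambda)=\lambda^s$, then $d\nu=\kappa(t)\,dt$ with
\[
\kappa(t)=\frac{\sin\pi s}\pi\,\frac{t^{2s}}{t^{4s}-2t^{2s}\cos\pi s+1}.
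\]
\end{lemma}

\begin{proof}
We treat here $\psi(\lambda)=\lambda^s$, and the general case in Appendix~\ref{app}. The function
\[
F(\lambda):=\frac1{\lambda^s-1}-\frac{1/s}{\lambda-1}
\]
is holomorphic in $\C\setminus(-\infty,0]$, since its singularity at $1$ is removable. It is continuous up to each side of the cut, and it is $O(|\lambda|^{-s})$ at infinity. Cauchy's formula gives
\[
F(\lambda)=\frac1\pi\int_0^\infty\frac{-\operatorname{Im}F(-\tau+i0)}{\lambda+\tau}\,d\tau
=\frac1\pi\int_0^\infty\frac{\tau^s\sin\pi s}{|\tau^se^{i\pi s}-1|^2}\,\frac{d\tau}{\lambda+\tau}.
\]
It remains to put $\tau=t^2$ and $\lambda=\xi^2$, and to recall that $2t/(\xi^2+t^2)$ is the Fourier transform of $e^{-t|x|}$.
\end{proof}

By \eqref{R}, the kernel $R$ is even, positive, and integrable. Both $R$ and $|R'|$ are decreasing in $(0,\infty)$, and
\begin{equation}\label{moment}
\int_0^\infty x\,|R'(x)|\,dx=\int_0^\infty R(x)\,dx=\int_0^\infty\frac{d\nu(t)}t<\infty.
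\end{equation}
The value $R(0)=\lim_{x\to0}R(x)$ may be infinite. For the fractional Laplacian, it is finite exactly when $s>1/2$.

Part $(i)$ of the next lemma is the monotonicity property from \cite{CCM1}, for our kernel. Part $(ii)$ is the estimate that allows for arbitrary patterns.

\begin{lemma}\label{lem:per}
The following hold.
\begin{itemize}
\item[$(i)$] For every $T>0$, the even function $R_T(x):=\sum_{j\in\Z}R(x+jT)$ is strictly decreasing in $[0,T/2]$.
\item[$(ii)$] If $\psi(\lambda)=\lambda^s$, then $\sum_{j\ne0}R(\pi j)<R(0)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $0\le x\le T$, summing two geometric series gives
\[
R_T(x)=\int_0^\infty\frac{\cosh\big(t(T/2-x)\big)}{\sinh(tT/2)}\,d\nu(t),
\]
and $(i)$ follows. To prove $(ii)$, note that $\kappa(1/t)=\kappa(t)$. Hence
\[
R(0)=\int_0^\infty\kappa(t)\,dt=\int_0^\infty\frac{1+t^{-2}}2\,\kappa(t)\,dt\ge\int_0^\infty\frac{\kappa(t)}t\,dt=\int_0^\infty R(x)\,dx.
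\]
Since $R$ is decreasing, $\sum_{j\neq0}R(\pi j)\le\frac2\pi\int_0^\infty R<R(0)$.
\end{proof}

We now turn \eqref{split} into a way of producing solutions.

\begin{lemma}\label{lem:system}
Let $\rho\in L^\infty(\R)$ and $z\in W^{2,\infty}(\R)$ satisfy $z''+z=-c\rho$.

Then, $u:=z+R*\rho$ solves $Lu=\lambda_0u+\rho$ in the sense of distributions.
\end{lemma}

\begin{proof}
Let $\varphi\in C_c^\infty(\R)$ and $\zeta:=L\varphi-\lambda_0\varphi\in W^{2,1}(\R)$. By \eqref{split},
\[
(\psi(\xi^2)-\lambda_0)\big(c+(\xi^2-1)\widehat R(\xi)\big)=\xi^2-1.
\]
That is, $c\zeta-(R*\zeta)''-R*\zeta=-\varphi''-\varphi$. Integrating by parts,
\[
c\int u\zeta=c\int z\zeta-\int(z''+z)(R*\zeta)=-\int z(\varphi''+\varphi)=c\int\rho\varphi.\qedhere
\]
\end{proof}

For $\rho\in L^\infty(\R)$ we define
\begin{equation}\label{S}
S(x):=\int_{-\infty}^xdy\int_x^{\infty}dy'\,\rho(y)\rho(y')\,|R'(y'-y)|.
\end{equation}
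The integral converges absolutely, by \eqref{moment}. We also write $G(t):=\int_0^th$.

\begin{lemma}\label{lem:energy}
Let $h$ and $z$ be bounded Lipschitz functions in $\R$. Let $\rho\in L^\infty(\R)$ satisfy $\rho=h(u)$ in $\R$, where $u:=z+R*\rho$.

Then, $\rho$, $u$, and $S$ are Lipschitz. Moreover,
\begin{equation}\label{energy}
\frac{(z')^2+z^2}{2c}+G(u)-S
\end{equation}
is constant in every interval in which $z''+z=-c\rho$.
\end{lemma}

\begin{proof}
Let $R_n(x):=\int_{(0,n]}e^{-t|x|}d\nu(t)$. Then $R_n'\in L^1\cap L^\infty$, $|R_n'|\le|R'|$, and $R_n\to R$ in $L^1$. Let $K$ be the Lipschitz constant of $h$ and fix $n$ with $K\|R-R_n\|_{L^1}\le1/2$. Since $z+R_n*\rho$ is Lipschitz, the equation $\rho=h(u)$ gives
\[
\|\rho(\cdot+\tau)-\rho\|_{L^\infty}\le C|\tau|+\tfrac12\|\rho(\cdot+\tau)-\rho\|_{L^\infty}\qquad\text{for all }\tau\in\R.
\]
Thus $\rho$ is Lipschitz, and so are $w:=R*\rho$ and $u$.

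Define $S_n$ by \eqref{S} with $R_n$ in place of $R$. Differentiating,
\[
S_n'(x)=\rho(x)\Big(\int_x^\infty\rho(y')|R_n'(y'-x)|\,dy'-\int_{-\infty}^x\rho(y)|R_n'(x-y)|\,dy\Big)=\rho(x)\,(R_n*\rho)'(x).
\]
As $n\to\infty$, we have $S_n\to S$ pointwise and $(R_n*\rho)'=R_n*\rho'\to w'$ uniformly. Hence $S$ is Lipschitz and $S'=\rho w'$. The derivative of \eqref{energy} is therefore $-\rho z'+\rho(z'+w')-\rho w'=0$.
\end{proof}

\section{Existence of solutions with prescribed heights}\label{s:existence}

Let $\omega\in\{0,1\}^\Z$. Let $P$ be either an even period of $\omega$, or $P=\infty$ if no periodicity is imposed. We denote by $\MM$ the set of sequences $\mu=(\mu_j)_{j\in\Z}$ with $0\le\mu_j\le\omega_j$ which are $P$-periodic when $P<\infty$. For $\mu\in\MM$ we set
\[
I_k(\mu):=\sum_{j\ne k}(-1)^{j-k}\mu_j\,R(\pi(j-k)).
\]
This sum will measure the effect of all the other bumps on the $k$-th half-wave. Both theorems follow from the next result.

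\begin{proposition}\label{prop}
Let $H\ge1$, $\epsilon\in(0,1/4)$, and let $\alpha,\beta\in\R$ satisfy $\alpha+\beta<R(0)$. There exist $\delta,\eta\in(0,\epsilon)$, depending only on $\psi,\alpha,\beta,\epsilon,H$, and independent of $H$ if $R(0)<\infty$, with the following property. Assume that $h$ satisfies \eqref{hyp} and that, for all $\mu\in\MM$ and $k\in\Z$,
\begin{equation}\label{dom}
I_k(\mu)\le\alpha\ \text{ if }\mu_k=0,\qquad I_k(\mu)\ge-\beta\ \text{ if }\mu_k=1.
\end{equation}

Then, $Lu=\lambda_0u+h(u)$ has a Lipschitz solution $u:\R\to(-2,2)$ which satisfies $(i)$ and $(ii)$ of Theorem~\ref{main}, for points $x_k$ as in that theorem. If $P<\infty$, it has period $x_P$.
\end{proposition}

\begin{proof}
We use the Schauder--Tychonoff theorem: a continuous self-map of a nonempty compact convex subset of a locally convex space has a fixed point. The proof has four parts.

\smallskip
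{\it\underline{Part 1} $($\underline{Parameters and configurations}$)$.}
For $0<r\le1/10$ let
\[
e(r):=\sum_{j\ne0}\Big(R\big((\pi-3r)|j|\big)-R\big((\pi+3r)|j|\big)\Big).
\]
By dominated convergence, $e(r)\to0$ as $r\to0$. Thus we can fix $r\le\min\{\epsilon,1/10\}$ such that
\[
6\gamma:=R(2r)-2cr-2e(r)-\alpha-\beta>0.
\]
We write $e=e(r)$ and $J:=[\pi/2-r,\pi/2+r]$. For a small number $m\in(0,r/2)$, to be chosen below, we set
\begin{equation}\label{param}
\delta:=\gamma m,\qquad\eta:=m^2,\qquad A:=1-3\delta-(\alpha+e)m.
\end{equation}
A second number $m_-\in(0,m)$ will be chosen after $m$. The constants $C$, and those implicit in $O(\cdot)$, depend only on $\psi$, $\alpha$, $\beta$, and $r$.

Extend $h$ by constants outside $[-2,2]$. Write $h=h_0+h_1$, where $h_0$ is the truncation of $h$ at the levels $\pm\eta$. By \eqref{hyp}, and since $\eta\le1/4$,
\begin{equation}\label{h1}
h_1=0\text{ in }[-1+\delta,1-\delta],\qquad0\le\sgn(t)h_1(t)\le H,\qquad|h_1(t)|\ge\tfrac14\text{ if }|t|\ge1+\delta.
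\end{equation}

A \emph{configuration} is a sequence $(\ell_k,b_k,g_k)_{k\in\Z}$, $P$-periodic if $P<\infty$, such that:
\begin{itemize}
\item[---] $\ell_k\in[\pi-r,\pi+r]$;
\item[---] $b_k\in L^\infty(0,4)$ and $|b_k|\le m^2$;
\item[---] $g_k\in L^\infty(0,4)$ vanishes outside $J$ and $0\le g_k\le H+1$. Its mass $m_k:=\int g_k$ belongs to $[m_-,m]$ if $\omega_k=1$, and $m_k=0$ if $\omega_k=0$.
\end{itemize}
We give $L^\infty(0,4)$ its weak-$*$ topology. With the product topology, the configurations form a nonempty, convex, compact, and metrizable set $X$.

Given a configuration, let $x_0=0$ and $x_{k+1}=x_k+\ell_k$. Define
\[
\rho_k:=(-1)^kg_k+b_k,\qquad\rho(x_k+t):=\rho_k(t)\ \text{ for }0\le t<\ell_k,\qquad w:=R*\rho,
\]
and let $S$ be given by \eqref{S}. Since $R$ is even and decreasing in $(0,\infty)$,
\begin{equation}\label{Psi}
0\le R*g_k\le\Psi(m_k),\qquad\text{where }\Psi(\sigma):=\min\Big\{R(0)\,\sigma,\ (H+1)\int_{-\sigma}^\sigma R\Big\}
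\end{equation}
and $\Psi(0):=0$. Note that $\Psi(\sigma)\to0$ as $\sigma\to0$, uniformly in $H$ if $R(0)<\infty$.

\smallskip
{\it\underline{Part 2} $($\underline{Estimates valid for all configurations}$)$.}
On each side of $x_k$, the intervals $x_j+J$ lie at distances at least $1+3i$ from $x_k$, with $i=0,1,2,\dots$. Hence $|w(x_k)|\le Cm$. Separating the contributions of the $g_j$ and of the $b_j$ to \eqref{S}, we also get
\[
|S(x_k)|\le m^2\sum_{i,i'\ge0}|R'(2+3i+3i')|+2m^3\sum_{i\ge0}R(1+3i)+m^4\int_0^\infty R\le Cm^2.
\]
Here we used \eqref{moment} and the monotonicity of $R$ and $|R'|$. For $m$ small we can therefore define $A_k>0$ by
\begin{equation}\label{Ak}
\frac{A_k^2}{2c}+G(w(x_k))-S(x_k)=\frac{A^2}{2c},
\end{equation}
and we have $A_k=A+O(m^2)$.

Let $z_k$ be the solution of
\[
z_k''+z_k=-c\rho_k\ \text{ in }(0,4),\qquad z_k(0)=0,\qquad z_k'(0)=(-1)^kA_k,
\]
and put $u_k(t):=z_k(t)+w(x_k+t)$. By Duhamel's formula,
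\begin{equation}\label{zk}
(-1)^kz_k(t)=A\sin t-c\int_0^t\sin(t-y)\,g_k(y)\,dy+O(m^2).
\end{equation}
The same formula shows that $(-1)^kz_k=\sin t+O(m)$ in $C^1([0,4])$. Thus, for $m$ small, $z_k$ has exactly one zero in $[\pi-r,\pi+r]$, and this zero is simple. By \eqref{Psi},
\begin{equation}\label{close}
|(-1)^ku_k(t)-\sin t|\le\Psi(m)+Cm\qquad\text{for }t\in[0,\ell_k].
\end{equation}

We need a finer estimate in $J$. If $t,y\in J$ and $j\ne k$, then $x_k+t-x_j-y$ differs from $\pi(k-j)$ by at most $3r|k-j|$. Let $\mu:=(m_j/m)_{j}\in\MM$. By the definition of $e$,
\begin{equation}\label{field}
\big|(-1)^kw(x_k+t)-(R*g_k)(t)-mI_k(\mu)\big|\le em+Cm^2\qquad\text{for }t\in J.
\end{equation}
For $t\in J$, the integral in \eqref{zk} lies in $[0,2rm]$, and $(R*g_k)(t)\ge R(2r)m_k$.

Replacing by zero the entries $\mu_j$ with $j\equiv k$ modulo $P$ (only $\mu_k$, if $P=\infty$) changes $I_k(\mu)$ by at most $C\mu_k$. Hence \eqref{dom} gives $I_k(\mu)\le\alpha+C\mu_k$. From \eqref{param}, \eqref{Psi}, \eqref{zk}, and \eqref{field} we obtain
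\begin{equation}\label{upper}
(-1)^ku_k\le1-3\delta+\Psi(m_k)+Cm_k+Cm^2\qquad\text{in }J.
\end{equation}
If instead $m_k=m$ and $|t-\pi/2|\le2m$, the second half of \eqref{dom} gives
\begin{equation}\label{lower}
(-1)^ku_k(t)\ge A+\big(R(2r)-2cr-\beta-e\big)m-Cm^2=1+3\delta-Cm^2.
\end{equation}

We now fix $m$ so small that, in addition to the previous requirements,
\[
\Psi(m)+Cm<\min\Big\{\epsilon,\frac{1-\cos r}2\Big\},\qquad Cm^2<\delta<\min\Big\{\epsilon,\frac{1-\cos r}4\Big\}.
\]
If $R(0)<\infty$, this choice can be made independently of $H$. We then fix $m_-$ so that $\Psi(m_-)+Cm_-\le\delta$. By \eqref{close}, \eqref{upper}, and \eqref{lower}, every configuration has the following properties.
\begin{itemize}
\item[(a)] $(-1)^ku_k>0$ in $J$, and $|u_k|<1-2\delta$ in $[0,\ell_k]\setminus J$.
\item[(b)] If $m_k=0$, then $|u_k|<1-2\delta$ in $J$.
\item[(c)] If $m_k=m_-$, then $|u_k|<1-\delta$ in $J$.
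\item[(d)] If $m_k=m$, then $|u_k|>1+\delta$ in $[\pi/2-2m,\pi/2+2m]\subset J$.
\end{itemize}

\smallskip
{\it\underline{Part 3} $($\underline{A fixed point}$)$.}
We map each configuration to a new one $(\tilde\ell_k,\tilde b_k,\tilde g_k)_k$. Let $\tilde\ell_k$ be the zero of $z_k$ in $[\pi-r,\pi+r]$, and let $\tilde b_k:=h_0(u_k)$. If $\omega_k=0$, let $\tilde g_k:=0$. If $\omega_k=1$, set
\[
q_k:=\int_J|h_1(u_k)|,\qquad\tilde m_k:=\max\big\{m_-,\min\{m,2m_k-q_k\}\big\},
\]
and
\[
\tilde g_k:=\frac{\tilde m_k}{\max\{\tilde m_k,q_k\}}\Big(|h_1(u_k)|+\frac{(\tilde m_k-q_k)_+}{2r}\Big)\chi_J.
\]
Then $\int\tilde g_k=\tilde m_k$ and $0\le\tilde g_k\le H+m/(2r)\le H+1$. The construction commutes with even shifts of the index $k$. Hence it maps $X$ into $X$.

This map is continuous. Indeed, along a convergent sequence of configurations, each $\rho(x_k+\cdot)$ is uniformly bounded and converges weakly-$*$ in $L^\infty(\R)$. Since $R\in L^1$, the functions $w(x_k+\cdot)$ are equicontinuous and converge locally uniformly. The numbers $S(x_k)$ converge, because the kernel in \eqref{S} is integrable over the quadrant $\{y<x_k<y'\}$ and tensor products of bounded weakly-$*$ convergent sequences converge weakly-$*$. Therefore $A_k$ converges, $z_k$ converges in $C^1$, and $u_k$ converges uniformly. The convergence of $\tilde\ell_k$, $\tilde b_k$, and $\tilde g_k$ follows.

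From now on we consider a fixed point of this map. Let $\omega_k=1$, so that $\tilde m_k=m_k$. We claim that $q_k=m_k$. If $q_k>m_k$, then $\tilde m_k=m_k$ forces $m_k=m_-$. But then (c) and \eqref{h1} give $q_k=0$, a contradiction. If $q_k<m_k$, then $\tilde m_k=m_k$ forces $m_k=m$. But then (d) and \eqref{h1} give $q_k\ge\frac14\cdot4m=m$, again a contradiction. This proves the claim, and hence $g_k=|h_1(u_k)|\chi_J$.

By (a) and \eqref{h1}, we deduce that $(-1)^kg_k=h_1(u_k)$ in all of $[0,\ell_k]$. The same identity holds when $\omega_k=0$, since by (a) and (b) both sides vanish. Adding $b_k=h_0(u_k)$, we conclude that
\begin{equation}\label{fixed}
\rho_k=h(u_k)\ \text{ in }[0,\ell_k]\qquad\text{and}\qquad z_k(\ell_k)=0,\qquad\text{for all }k\in\Z.
\end{equation}

\smallskip
{\it\underline{Part 4} $($\underline{Matching of the derivatives}$)$.}
Define $z(x_k+t):=z_k(t)$ for $t\in[0,\ell_k]$, and $u:=z+w$. By \eqref{fixed}, $z$ is bounded and Lipschitz in $\R$, it vanishes at every $x_k$, and $\rho=h(u)$ in $\R$. Moreover, $z''+z=-c\rho$ in each interval $(x_k,x_{k+1})$.

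By Lemma~\ref{lem:energy}, the quantity \eqref{energy} is constant in $(x_k,x_{k+1})$. By \eqref{Ak}, its limit at $x_k$ is $A^2/(2c)$. Taking the limit at $x_{k+1}$ we get
\[
\frac{z_k'(\ell_k)^2}{2c}+G(w(x_{k+1}))-S(x_{k+1})=\frac{A^2}{2c}.
\]
Comparing with \eqref{Ak} for the index $k+1$, we see that $|z_k'(\ell_k)|=A_{k+1}$. Since $z_k'(\ell_k)$ has the sign of $(-1)^{k+1}$, it equals $z_{k+1}'(0)$. Thus $z\in W^{2,\infty}(\R)$ and $z''+z=-c\rho$ in the whole line. By Lemma~\ref{lem:system}, $u$ solves $Lu=\lambda_0u+h(u)$. It is Lipschitz by Lemma~\ref{lem:energy}.

Finally, \eqref{close} gives property $(i)$ and $|u|<2$. If $\omega_k=0$, then (a) and (b) give $|u|<1-2\delta$ in $[x_k,x_{k+1}]$. If $\omega_k=1$, then $q_k\ge m_->0$, and hence $|u|>1-\delta$ somewhere in that interval. This is property $(ii)$. If $P<\infty$, the configuration is $P$-periodic and $u$ has period $x_P$.
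\end{proof}

It remains to check condition \eqref{dom}. This is where Lemma~\ref{lem:per} is used.

\begin{proof}[Proof of Theorem~\ref{main}]
Take
\[
\alpha:=\sum_{j\ne0,\ j\text{ even}}R(\pi j)\qquad\text{and}\qquad\beta:=\sum_{j\text{ odd}}R(\pi j).
\]
Then $-\beta\le I_k(\mu)\le\alpha$ for all $\omega$, $\mu$, and $k$. By Lemma~\ref{lem:per} $(ii)$, we have $\alpha+\beta<R(0)$. Thus Proposition~\ref{prop} applies, with $\lambda_0=1$. The last assertion of the theorem holds because $R(0)<\infty$ for $s>1/2$. Since $u$ and $u+h(u)$ are bounded and Lipschitz, the regularity theory in \cite[Section~2]{Sil} shows that the equation holds pointwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
For $(i)$ we take $P=2N$ and $T=2\pi N$. Every $\mu\in\MM$ equals a constant $\mu_0\in[0,1]$ on $2N\Z$ and vanishes elsewhere. Hence
\[
I_k(\mu)=(-1)^k\mu_0R_T(\pi k)\ \text{ if }k\notin2N\Z,\qquad I_k(\mu)=\mu_0\sum_{j\neq0}R(jT)\ \text{ if }k\in2N\Z.
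\]
By Lemma~\ref{lem:per} $(i)$, condition \eqref{dom} holds with $\alpha:=R_T(2\pi)$ and $\beta:=-\sum_{j\ne0}R(jT)$. The inequality $\alpha+\beta<R(0)$ is equivalent to $R_T(2\pi)<R_T(0)$, which is true by the same lemma.

For $(ii)$, note that $I_k(\mu)\le0$ if $k$ is odd and $I_k(\mu)\ge0$ if $k$ is even. For even $k$, list the points of $2N\Z\setminus\{k\}$ by increasing distance to $k$. These distances are at least $2,N,2N,3N,\dots$. Thus \eqref{dom} holds with
\[
\beta:=0\qquad\text{and}\qquad\alpha:=R(2\pi)+\sum_{i\ge1}R(\pi Ni).
\]
The last sum tends to zero as $N\to\infty$. Hence $\alpha<R(0)$ for large $N$.
\end{proof}

\section{Failure of the ODE classification}\label{s:failure}

We first check that $\omega$ can be read off from the graph of $u$. Call an \emph{arch} of $u$ any connected component of $\{u\ne0\}$ on which $|u|$ exceeds $1/2$ somewhere.

Let $u$ be as in Theorem~\ref{main}. Since $\epsilon<1/4$, the points of $[x_k,x_{k+1}]$ where $|u|>1/2$ lie in the subinterval where $\sin(x-x_k)>1/4$. In this subinterval $(-1)^ku>0$, and $|u|>1/2$ at its midpoint. Hence the arches, from left to right, are indexed by $k\in\Z$. The $k$-th arch has sign $(-1)^k$, and its height exceeds $1-\delta$ if and only if $\omega_k=1$. Consequently:
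\begin{itemize}
\item[---] if two of these solutions are translates of each other, their sequences differ by a shift;
\item[---] if $u$ is periodic, then so is $\omega$;
\item[---] if $u$ is even about some point, then $\omega_{2j-k}=\omega_k$ for some $j\in\Z$ and all $k\in\Z$.
\end{itemize}
For instance, the periodic repetition of $1100$ gives a periodic solution with only four arches per period and no axis of symmetry.

\begin{proof}[Proof of Corollary~\ref{cor}]
We only use sequences with $\omega_k=0$ for all odd $k$. There is a continuum of nonperiodic sequences of this kind, and each has countably many shifts. The corresponding solutions are nonperiodic, and they have no limit at $\pm\infty$ by Theorem~\ref{main} $(i)$. Next, let $(\omega_{2j})_j$ be the periodic repetition of $001011$. The reversed word $110100$ is not a cyclic permutation of it. Thus the periodic solution given by Theorem~\ref{main} $(iii)$ is not even about any point. It remains to exhibit the nonlinearities.

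Take $\epsilon=1/8$ and $H=2$. Let $h_*$ be smooth, odd, and nondecreasing, with $h_*=0$ in $[0,1]$ and $h_*=1$ in $[1+\delta,2]$. Every Lipschitz function $h$ with $|h-h_*|\le\eta$ in $[-2,2]$ satisfies \eqref{hyp}. Hence $(i)$ follows from the Weierstrass theorem.

For $(ii)$, extend $f_*(t):=t+h_*(t)$ from $[-2,2]$ to a smooth odd function $f$ which is positive in $(0,3)$ and negative in $(3,\infty)$, with $f'(3)<0$. Then $W:=-\int_3^tf$ is an even potential with two nondegenerate wells at $\pm3$, and our solutions take values in $(-2,2)$.

For $(iii)$, recall that $\delta$ and $\eta$ do not depend on $H$ when $s>1/2$. Let $p$ be so large that $(1-\delta)^p\le\eta$. If $p$ is odd, $h(t)=t^p$ satisfies \eqref{hyp} with $H=2^p$. If $p$ is even, let $h(t)=t^p$ for $t\ge-1+\delta$, $h(t)=-1$ for $t\le-1-\delta$, and let $h$ be affine in between. This function satisfies \eqref{hyp} too. Since $\omega_k=0$ for odd $k$, our solutions are larger than $-1+\delta$. Thus they solve the equation with $u+u^p$.

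For $(iv)$, let $f_0(t_0)=0$ and let $\sigma>0$ be small. Consider the continuous function $f_\sigma$ which equals $\sigma f_*((t-t_0)/\sigma)$ for $|t-t_0|\le2\sigma$, equals $f_0$ for $|t-t_0|\ge3\sigma$, and is affine in the two remaining intervals. Then $f_\sigma\to f_0$ uniformly as $\sigma\to0$. Choose a polynomial $f$ with $|f-f_\sigma|\le\sigma\eta$ for $|t-t_0|\le1/\sigma$. The function $h(t):=\sigma^{-1}f(t_0+\sigma t)-t$ is within $\eta$ of $h_*$ in $[-2,2]$. If $u$ is given by Theorem~\ref{main} for this $h$, then $t_0+\sigma u$ solves \eqref{eq}. Letting $\sigma\to0$ along a sequence finishes the proof.
\end{proof}

\appendix

\section{The splitting for complete Bernstein functions}\label{app}

We complete here the proof of Lemma~\ref{lem:split}. Recall that a Pick function is a holomorphic function in the upper half-plane with nonnegative imaginary part. We use the following characterization of Stieltjes functions; see \cite[Chapters~2 and~7]{SSV}. If $F\ge0$ in $(0,\infty)$, $F$ is holomorphic in $\C\setminus(-\infty,0]$, and $-F$ is a Pick function, then
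\begin{equation}\label{stieltjes}
F(\lambda)=\frac a\lambda+b+\int_{(0,\infty)}\frac{d\sigma(\tau)}{\lambda+\tau}
\end{equation}
for some $a,b\ge0$ and some positive measure $\sigma$.

\begin{proof}[Proof of Lemma~\ref{lem:split} for general $\psi$]
Since $\psi$ is not constant, $\operatorname{Im}\psi>0$ in the upper half-plane and $\psi'>0$ in $(0,\infty)$. Therefore $-1/(\psi-\lambda_0)$ is a Pick function, whose only singularity in $\C\setminus(-\infty,0]$ is a simple pole at $1$ with residue $-c$. This pole corresponds to an atom in the Nevanlinna representation, and removing the atom leaves a Pick function. That is,
\[
F(\lambda):=\frac1{\psi(\lambda)-\lambda_0}-\frac c{\lambda-1}
\]
is holomorphic in $\C\setminus(-\infty,0]$ and $-F$ is a Pick function. In particular, $F$ is nonincreasing in $(0,\infty)$. As $\psi$ is unbounded, $F(\lambda)\to0$ when $\lambda\to+\infty$. Hence $F\ge0$ in $(0,\infty)$, and \eqref{stieltjes} holds with $b=0$.

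Since $\psi(0^+)<\lambda_0$, the limit $F(0^+)$ is finite. Thus $a=0$ and $\int\tau^{-1}d\sigma<\infty$. The measure $\sigma$ is not zero, because $F\equiv0$ would make $\psi$ affine. Finally, let $\nu$ be the image of $d\sigma(\tau)/(2\sqrt\tau)$ under $\tau\mapsto t=\sqrt\tau$. Then $\int t^{-1}d\nu<\infty$ and
\[
F(\xi^2)=\int_0^\infty\frac{2t}{\xi^2+t^2}\,d\nu(t)=\widehat R(\xi).\qedhere
\]
\end{proof}

\end{document}
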